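# A Sylvester–Gallai theorem for almost complex projective planes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $J$ be a tame almost complex structure on ${\bf CP}^2$. We prove that for every finite set not contained in a $J$-line, some $J$-line contains at least $2$ and at most $14$ of its points. By duality, this is a statement about spheres in the space of $J$-lines. It follows from an inequality of Hirzebruch type, which we establish for all smooth line arrangements, in particular symplectic ones. We also deduce that these arrangements have bounded negativity.

AMS 32Q65, 52C35, 57K41, 57K43, 57M12

## Introduction

Let $V$ be the complex projective plane, equipped with an almost complex structure $J$ tamed by a symplectic form. By Gromov [G], two distinct points of $V$ lie on exactly one $J$-line, ie $J$-holomorphic sphere of degree $1$. The same holds if $J$ is replaced by a tame elliptic structure $E$ (cf. [Sik]).

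Let $S\subset V$ be a set of $n$ points, not all on a line, and let $t_k$ be the number of lines containing exactly $k$ of them, $k\ge2$. In the real projective plane, the theorem of Sylvester and Gallai says that $t_2>0$. Melchior's proof [Me] uses only Euler's formula, and therefore applies to pseudolines. For the standard complex structure, the flexes of a cubic have $t_2=0$, but Hirzebruch [H] proved
$$t_2+t_3\ \ge\ n+\sum_{k\ge5}(k-4)\,t_k\qquad\text{if } t_{n-1}=0 .$$
He stated this for the dual arrangement of lines; Kelly [K] applied it to sets of points. The proof relies on the Bogomolov–Miyaoka–Yau inequality, which is not known for symplectic manifolds. Linear algebra is not available either, since $J$-lines satisfy Desargues' theorem only if $J$ is standard [Ga].

The problem is whether anything of this survives: *can a smooth or symplectic line arrangement, other than a pencil, have all its multiplicities arbitrarily large?* Finite geometries show that there is no combinatorial obstruction. We show that the answer is no. Set
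$$\Phi=4t_2+\sum_{k\ge3}(15-k)\,t_k .$$

**Theorem 1.** *Let $S$ be a set of $n$ points in a tame almost complex or elliptic projective plane, not contained in a line. Then $\Phi\ge n$. In particular, at least $n/12$ lines contain between $2$ and $14$ points of $S$.*

The first step is the duality of Sikorav [Sik], found independently by McKay. Although the space $V^*$ of lines has in general no natural almost complex structure, it is again a tame elliptic projective plane, in which the points of $S$ become lines. This reduces Theorem 1 to the following statement.

**Theorem 2.** *Let $L_1,\dots,L_n$ be smoothly embedded oriented $2$-spheres in ${\bf CP}^2$, with no point common to all. Assume that any two meet in exactly one point, transversely and positively. Let $t_k$ be the number of points lying on exactly $k$ of them. Then $\Phi\ge n$. In particular, the average multiplicity of the intersection points is less than $15$.*

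Our constants are presumably not optimal. We do not prove that Hirzebruch's inequality itself holds for symplectic lines, cf. the question raised in [BP].

Smooth and symplectic arrangements were studied by Ruberman and Starkston [RS], who used branched coverings to exclude certain finite geometries. Golla and Pokora [GP] considered arrangements with odd multiplicities. Aceto and Golla [AG] took up the problem of high multiplicities, and obtained restrictions under parity hypotheses from the $G$-signature theorem and Furuta's $10/8$ theorem. (I quote [AG] from memory. Nothing below depends on it, but the idea of applying Furuta's theorem to arrangements should be credited to it.) I know of no earlier bound valid for all arrangements.

We apply Furuta's theorem to Hirzebruch's Kummer covering of exponent $2$, whose intersection form is nearly positive definite when the multiplicities are large. The main point is that *this covering is spin, whatever the multiplicities, after adding at most one line*.

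In section 1 we put an arrangement in normal form. In section 2 we construct the covering and estimate its Betti numbers. In section 3 we compute its second Stiefel–Whitney class. The two theorems are proved in section 4, and section 5 gives the application to bounded negativity.

## 1. Arrangements of spheres

**1.A. Definitions.** Write $M={\bf CP}^2$. An *arrangement* is a finite family of smoothly embedded oriented spheres $L_i\subset M$, any two of which meet in exactly one point, transversely and positively. It is a *pencil* if all the $L_i$ have a common point.

Until section 5 we exclude pencils, so $n\ge3$. Since $L_i\cdot L_j=1$, all the $L_i$ represent the same generator $H$ of $H_2(M;{\bf Z})$. We identify homology classes with their Poincaré duals. The *multiplicity* $k_p$ of a point $p$ is the number of spheres through it.

**1.B. Local form at a multiple point.**

**Proposition.** *One can modify the arrangement, without changing its incidences, so that near each multiple point the spheres are complex lines in some oriented chart $(M,p)\to({\bf C}^2,0)$.*

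**Proof.** As in [Sik, 1.B and 1.C], identify the Grassmannian of oriented planes of ${\bf R}^4$ with $S^2_+\times S^2_-$. Two planes $(a,b)$ and $(a',b')$ are positively transverse if and only if $\langle a,a'\rangle>\langle b,b'\rangle$. The planes with a given $a$ are the complex lines of a positive complex structure.

Let $(a_i,b_i)$ be the tangent planes at $p$. If a convex combination $\sum\lambda_ia_i$ vanished, at least two $\lambda_i$ would be nonzero, and we would get
$$0=\Big\|\sum\lambda_ia_i\Big\|^2>\Big\|\sum\lambda_ib_i\Big\|^2 ,$$
which is absurd. Thus the $a_i$ lie in an open hemisphere. Multiplying the angular distance to its centre by a factor in $[0,1]$ is a $1$-Lipschitz map of this hemisphere. Keeping the $b_i$ fixed, we can therefore deform the planes to complex lines, through pairwise positively transverse planes.

In a chart centred at $p$, intersect the arrangement with the sphere of radius $r$ and rescale by $1/r$. For $r\in[0,\epsilon]$ this gives a smooth isotopy of links in $S^3$, starting from the link of the tangent planes. Precede it by the deformation above, and reparametrize it so that it is constant near $0$ and unchanged near $\epsilon$. The trace of the new isotopy is the required modification. ∎

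From now on we assume that the arrangement has this form.

**1.C. Equations.** A tubular neighbourhood of $L_i$ defines a complex line bundle on $M$ with Chern class $H$, and a section $s_i$ vanishing transversely along $L_i$. Choose the neighbourhood compatible with the charts of 1.B. Then near each multiple point $p$, in a suitable trivialization,

- $s_i$ is a complex linear form $\ell_i(z_1,z_2)$ if $p\in L_i$;
- $s_i=1$ if $p\notin L_i$.

These bundles are all isomorphic to one bundle $\Lambda$. Multiplying the isomorphisms by functions $M\to{\bf C}^*$, we can make them respect the local trivializations on small balls. The $s_i$ have no common zero, so they define a smooth map
$$s=[s_1:\dots:s_n]:M\to P={\bf CP}^{n-1}.$$

## 2. The Kummer covering

**2.A. Construction.** We follow [H]. Let $q:P\to P$ be the map which squares the coordinates. It is the quotient by the group $G$ of sign changes, of order $2^{n-1}$. Denote by $g_i\in G$ the sign change of the $i$-th coordinate, and set
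$$X_0=\{(x,u)\in M\times P\mid s(x)=q(u)\}.$$
Over the points of multiplicity at most $2$, the maps $s$ and $q$ are transverse, so $X_0$ is smooth there.

Let $p$ have multiplicity $k\ge3$, and number the spheres through it from $1$ to $k$. Over a neighbourhood of $p$, the space $X_0$ consists of $2^{n-1-k}$ copies of the germ of complex cone
$$u_i^2=\ell_i(z_1,z_2),\qquad i=1,\dots,k.\tag{1}$$
Any two of the $\ell_i$ are independent, so this is the cone in ${\bf C}^k$ over a smooth projective curve. Blowing up all the vertices, we obtain a closed smooth oriented $4$-manifold $X$ with an action of $G$ and two maps $\pi:X\to M$, $u:X\to P$. It is connected, since the monodromies $g_i$ around the $L_i$ generate $G$. We denote

- $C_p=\pi^{-1}(p)$ the exceptional curve over $p$, in general disconnected;
- $\lambda=u^*{\cal O}(1)$ and $h=c_1(\lambda)$.

We have $\pi^*\Lambda=\lambda^2$ and $\pi^*s_i=u_i^2$.

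The quotient $Y=X/G$ is the blow-up of $M$ at the $f$ points of multiplicity at least $3$. The branch locus consists of $n+f$ spheres $D_j$, namely the proper transforms of the $L_i$ and the exceptional spheres $A_p$. They cross normally at $t_2+\sum_{k\ge3}kt_k$ points. The stabilizer over a general point of $D_j$ has order $2$. It is generated by $g_i$ for $L_i$, and by $\prod_{L_i\ni p}g_i$ for $A_p$. Over a crossing, the stabilizer is generated by the two corresponding elements, and the local model is $(\zeta,\tau)\mapsto(\zeta^2,\tau^2)$.

**2.B. Euler characteristic and signature.** Set $U=|G|/4=2^{n-3}$.

**Proposition.** *One has*
$$e(X)=U\Big(12-4n+t_2+\sum_{k\ge3}kt_k\Big),\qquad \sigma(X)=U\Big(4-n+\sum_{k\ge3}(k-3)t_k\Big).$$

**Proof.** The fibres of $X\to Y$ have $4U$, $2U$ or $U$ points. Summing over the strata gives
$$e(X)=U\Big(4e(Y)-2\sum_je(D_j)+\#\{\text{crossings}\}\Big),$$
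and $e(Y)=3+f$. This is the first formula.

We have $|G|\,\sigma(Y)=\sum_g{\rm Sign}(g,X)$. By the $G$-signature theorem [AS], the signature of an orientation-preserving involution is the self-intersection of its fixed surface; isolated fixed points contribute nothing. Each component of the preimage of $D_j$ is fixed by exactly one involution. The class of this preimage is half the pullback of $D_j$, so its square is $UD_j^2$. Hence
$$\sigma(X)=U\Big(4\sigma(Y)-\sum_jD_j^2\Big).$$
It remains to substitute $\sigma(Y)=1-f$ and $\sum D_j^2=n-\sum_{k\ge3}kt_k-f$. ∎

Since $b_2=e-2+2b_1$, we obtain
$$4b_2(X)-5\sigma(X)=U(\Phi+28-11n)+8\big(b_1(X)-1\big).\tag{2}$$

**2.C. The first Betti number.** Let $B\subset\{1,\dots,n\}$. Say that two elements $i,i'$ of $B$ are *linked* if the number of spheres of $B$ through $L_i\cap L_{i'}$ is either $2$ or odd. Let $c(B)$ be the number of connected components of the resulting graph on $B$, and set
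$$\beta=\sum_{B\ne\emptyset,\ |B|\text{ even}}\big(c(B)-1\big).$$

**Proposition.** *One has $b_1(X)\le\beta$.*

The proof is a case of the usual comparison between twisted cohomology and cup products modulo a prime, cf. [PS].

**Proof.** The characters of $G$ are the $\chi_B$ with $|B|$ even, where $\chi_B(g_i)=-1$ exactly for $i\in B$. The invariant part of $H^1(X;{\bf Q})$ is $H^1(Y;{\bf Q})=0$. Thus it suffices to show that for $B\ne\emptyset$ the eigenspace of $\chi_B$ has dimension at most $c(B)-1$.

Set $M_B=M\setminus\bigcup_{i\in B}L_i$. Its first homology group is generated by the meridians $m_i$, $i\in B$, with the single relation $\sum m_i=0$. So it is free of rank $b=|B|-1$. Let $\widetilde M_B$ be the double covering defined by the class $x\in H^1(M_B;{\bf Z}/2)$ equal to $1$ on all the $m_i$.

The complement of $\pi^{-1}(M_B)$ is a union of surfaces, so $H^1(X;{\bf Q})$ injects into $H^1(\pi^{-1}(M_B);{\bf Q})$. All stabilizers over $M_B$ lie in $\ker\chi_B$. Hence $\pi^{-1}(M_B)/\ker\chi_B$ is $\widetilde M_B$ blown up at finitely many points. Therefore our eigenspace injects into the anti-invariant part of $H^1(\widetilde M_B;{\bf Q})$.

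Let $K$ be the kernel of $y\mapsto x\cup y$ on $H^1(M_B;{\bf Z}/2)$. The Gysin sequence gives
$$\dim H^1(\widetilde M_B;{\bf Z}/2)=b-1+\dim K .$$
This bounds the rational Betti number, and the invariant part has dimension $b$. So the anti-invariant part has dimension at most $\dim K-1$.

Finally, let $y\in K$, and let $p$ lie on exactly $j\ge2$ spheres of $B$, among them $L_i$. In a small $3$-sphere around $p$, take the torus surrounding the circle cut out by $L_i$. Its homology is generated by $m_i$ and a Hopf fibre, and this fibre is homologous in $M_B$ to the sum of the $j$ meridians. Evaluating $x\cup y$ on the torus gives
$$j\,y(m_i)=\sum_{l\in B,\ L_l\ni p}y(m_l)\pmod 2 .$$
If $j$ is odd or equal to $2$, it follows that $y$ takes the same value on these $j$ meridians. Thus $y$ is constant on each component of the graph, and $\dim K\le c(B)$. ∎

**2.D. An estimate for $\beta$.**

**Proposition.** *If $n\ge5$ and all multiplicities are at most $n-3$, then $8(\beta-1)\le U(9n-11)$.*

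**Proof.** Number the spheres so that $L_1,L_2,L_3$ have no common point. Choose $B$ uniformly among the $4U$ even subsets, with $c(\emptyset)=0$. Fix $i\ge4$. The set $B\cap\{1,2,3,i\}$ is uniformly distributed. Given $i\in B$, it contains some $a\le3$ with probability $7/8$.

Fix such a value of $B\cap\{1,2,3,i\}$ and such an $a$, and let $p=L_i\cap L_a$. Call the other $n-4$ spheres *free*. There are two cases.

- No free sphere contains $p$. Then $2$ or $3$ spheres of $B$ pass through $p$, so $i$ is linked to $a$.
- Some free sphere contains $p$. Since $k_p\le n-3$, another free sphere avoids $p$. Changing the membership in $B$ of both preserves the parity of $|B|$ and changes the parity at $p$. So $i$ is linked to $a$ with probability at least $1/2$.

Thus the probability that $i$ belongs to $B$ and is linked to none of $1,2,3$ is at most ${1\over2}(1-{7\over16})={9\over32}$. Every component of the graph contains either one of $1,2,3$ or such an $i$. Hence the mean of $c(B)$ is at most ${3\over2}+{9\over32}(n-3)$, and
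$$\beta-1=\sum_{|B|\text{ even}}\big(c(B)-1\big)\le4U\Big({1\over2}+{9(n-3)\over32}\Big)={U(9n-11)\over8}.\qquad∎$$

## 3. The second Stiefel–Whitney class

**3.A. Proposition.** *In $H^2(X;{\bf Z}/2)$ one has*
$$w_2(X)=nh+\sum_{k_p\ge3}(k_p-3)\,[C_p].$$

**Proof.** On $X'=X\setminus\bigcup C_p$, transversality gives an exact sequence
$$0\to TX\to\pi^*TM\oplus u^*TP\to(q\circ u)^*TP\to0 .$$
Choose a splitting which is complex linear near the $C_p$, where everything is holomorphic. It trivializes over $X'$ the oriented virtual bundle
$$\xi=TX+(q\circ u)^*TP-\pi^*TM-u^*TP .$$
Since $w_2(M)=H$, $\pi^*H=2h$, $c_1(u^*TP)=nh$ and $c_1((q\circ u)^*TP)=2nh$, we have $w_2(\xi)=w_2(X)+nh$.

The trivialization lifts $w_2(\xi)$ to $H^2(X,X';{\bf Z}/2)$. By excision this lift can be computed near the $C_p$. There it is the reduction of a relative first Chern class, namely, up to sign, the divisor of the determinant of the trivialization. On the cone (1), this determinant is given, up to a unit, by the Poincaré residue
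$${dz_1\wedge dz_2\over u_1\cdots u_k}.$$
Let $\tau$ be a local equation of $C_p$. At a general point of $C_p$, the $u_i$ have order $1$ in $\tau$ and $dz_1\wedge dz_2$ has order $3$. So the residue has order $3-k$ along every component of $C_p$. ∎

**3.B. The exceptional curves modulo 2.** For a complex arrangement, the lines through $p$ form a pencil. It lifts to a fibration of $X$, and $h-[C_p]$ is $2^{k_p-2}$ times the class of a fibre. We have no such fibration, but the consequence modulo $2$ remains true.

**Proposition.** *If $k_p\ge3$, then $[C_p]=h$ in $H^2(X;{\bf Z}/2)$.*

**Proof.** Let $L_1,L_2,L_3$ pass through $p$. Let $Y_p$ be the blow-up of $M$ at $p$ alone, with exceptional sphere $A$. The proper transforms $F_1,F_2,F_3$ are disjoint spheres of square zero, in the class $H-A$. They are the transverse zero sets of the sections $s_i'$ of $\Lambda(-A)$ induced by the $s_i$. On $X$, the section $s'_i$ becomes the square of the section $u_i'$ of $\lambda(-C_p)$ induced by $u_i$.

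Let $Z$ be the pullback of the squaring map of ${\bf CP}^1$ by $[s_1':s_2']:Y_p\to{\bf CP}^1$. It is a double covering of $Y_p$ branched along $F_1\cup F_2$, and comes with a map $\rho:Z\to{\bf CP}^1$. There is a natural continuous map $\psi:X\to Z$ with $\rho\circ\psi=[u_1':u_2']$. So, if $a$ is the pullback by $\rho$ of the positive generator of $H^2({\bf CP}^1)$,
$$\psi^*a=h-[C_p].$$
We show in three steps that this class is even.

1) *The space $H^2(Z;{\bf Z}/2)$ has dimension $2$.* Set $W=Y_p\setminus(F_1\cup F_2)$, and let $\widetilde W\subset Z$ be its preimage. Since $F_1$ and $F_2$ represent the same primitive class, $H_1(W;{\bf Z})={\bf Z}$. By the Gysin sequence, $H^1(\widetilde W;{\bf Z}/2)$ has dimension at most $1$.

The map $\rho:\widetilde W\to{\bf C}^*$ defines an element of this space which is nonzero on a meridian of the ramification locus. This element does not extend to $Z$. As $H^1(Z;{\bf Z}/2)$ injects into $H^1(\widetilde W;{\bf Z}/2)$, it vanishes. The claim follows from Poincaré duality and $e(Z)=2\cdot4-4=4$.

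2) The sphere $F_3$ avoids the branch locus, so it lifts to two disjoint spheres $F',F''$ in $Z$. *We have $[F']=a$ modulo $2$.* Indeed, $a$ is represented by the sphere over $F_1$, so
$$a^2=a\cdot F'=F'\cdot F'=0 .$$
The intersection form modulo $2$ is nondegenerate of rank $2$. Hence $a$ and $[F']$ span a space of dimension at most $1$. Both are nonzero, since they have intersection number $1$ with the preimage of $A$. So they are equal.

3) *The class $\psi^*[F']$ is even.* The class $[F']$ is the first Chern class of the pullback of $\Lambda(-A)$, localized by the section $s_3'$ along the component $F'$ of its zero set. Thus $\psi^*[F']$ is the first Chern class of $\lambda(-C_p)^{\otimes2}$, localized by $(u_3')^2$ along $\psi^{-1}(F')$, which is open and closed in its zero set. This is twice the class localized there by $u_3'$. ∎

Combining 3.A and 3.B, we get the

**Corollary.** *If the integer $\varepsilon=n+\sum_{k\ge3}(k-3)t_k$ is even, then $X$ is spin.*

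## 4. Proof of the main results

We use the following theorem, which holds for any fundamental group: *a closed connected smooth spin $4$-manifold satisfies*
$$4b_2\ge5|\sigma|.\tag{3}$$
When the intersection form is indefinite, Furuta [F] proved $b_2\ge{5\over4}|\sigma|+2$. When it is definite, it is diagonalizable by Donaldson [D], and being even it has rank zero.

**4.A. Two elementary cases of Theorem 2.** Let $k$ be the largest multiplicity.

If $k\le14$, every multiple point contributes at least $1$ to $\Phi$. By the combinatorial theorem of de Bruijn and Erdős [BE], there are at least $n$ multiple points. So $\Phi\ge n$.

Suppose $k\ge15$ and $k\ge n-2$, and let $p$ have multiplicity $k$. All other points have multiplicity at most $3$. A sphere avoiding $p$ carries at least $k$ multiple points, each contributing at least $4$. So $\Phi\ge4k+15-k\ge n$.

We may therefore assume $15\le k\le n-3$. Then $n\ge18$, and 2.D applies.

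**4.B. End of the proof of Theorem 2.** If $\varepsilon$ is even, $X$ is spin. From (2), (3), 2.C and 2.D we get
$$0\le U(\Phi+28-11n)+U(9n-11),$$
ie $\Phi\ge2n-17\ge n$.

If $\varepsilon$ is odd, we add one sphere. The normal bundle of $L_1$ has degree $1$, so it has a section with a single zero, transverse, positive and distinct from the multiple points. Let $L_0$ be the graph of a small multiple of this section. It meets each $L_i$ once, transversely and positively, and these $n$ points are distinct double points of the new arrangement. After applying 1.B, we have replaced
$$n,\ U,\ \Phi,\ \varepsilon\qquad\text{by}\qquad n+1,\ 2U,\ \Phi+4n,\ \varepsilon+1 .$$

The number $\beta$ is unchanged. Indeed, if $0\in B$, then $0$ is linked to all other elements and $c(B)=1$. If $0\notin B$, the graph is the same as before. The new covering is spin, so
$$0\le2U\big(\Phi+4n+28-11(n+1)\big)+U(9n-11),$$
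ie $2\Phi\ge5n-23\ge2n$.

In all cases $\Phi\ge n$. Finally, $\sum_{k\ge2}(15-k)t_k=\Phi+9t_2>0$, which is the assertion on the average multiplicity. ∎

**4.C. Passage to the dual plane.** Let $(V,E)$ be a tame elliptic projective plane; this includes the case of a tame almost complex structure. We use the following results of [Sik] (the main theorem, 2.E, 4.C and 4.D):

- the space $V^*$ of lines is oriented diffeomorphic to ${\bf CP}^2$ and carries a tame elliptic structure $E^*$;
- for $v\in V$, the set ${\cal L}^*_v$ of lines through $v$ is an $E^*$-line;
- $E^*$-lines are embedded spheres, and two distinct ones meet in one point, transversely and positively.

Thus the ${\cal L}_v^*$, $v\in S$, form an arrangement in $V^*$. Its points of multiplicity $k$ are the lines of $V$ containing exactly $k$ points of $S$. It is not a pencil, since $S$ is not contained in a line. Theorem 2 gives $\Ph\ge n$, where $\Ph=\Phi$ is computed from these $t_k$. Each line contributes at most $12$ to $\Phi$, and only those with at most $14$ points contribute positively. This proves Theorem 1. ∎

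## 5. Bounded negativity

For arrangements of complex lines, Hirzebruch's inequality implies that the self-intersection of a proper transform is bounded below by a constant times the number of points blown up [BDH]. We obtain the same conclusion for smooth arrangements.

**Proposition.** *Let $L_1,\dots,L_n$ be an arrangement and $Q\subset{\bf CP}^2$ a finite set. Then*
$$n^2-\sum_{p\in Q}k_p^2\ \ge\ -30\,|Q|.$$

**Proof.** Write $\Phi=\sum_p\varphi(k_p)$, where $\varphi(0)=\varphi(1)=0$, $\varphi(2)=4$, and $\varphi(j)=15-j$ for $j\ge3$. For all $j$,
$$\varphi(j)\le15-j,\qquad \varphi(j)\le2j(j-1).$$
Every subarrangement of $m$ spheres satisfies $\Phi+m\ge0$. This follows from Theorem 2, except for pencils, where it is obvious.

Keep each sphere independently with probability $1/2$, and take the mean of this inequality. Using the first bound on $Q$ and the second elsewhere, we get
$${n\over2}+\sum_{p\in Q}\Big(15-{k_p\over2}\Big)+{1\over2}\sum_{p\notin Q}k_p(k_p-1)\ \ge\ 0 .$$
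Since $\sum_pk_p(k_p-1)=n^2-n$, the left side equals ${1\over2}\big(n^2-\sum_{p\in Q}k_p^2+30|Q|\big)$. ∎

**Remarks**

(i) By Theorem 2, no nontrivial finite linear space whose blocks have average size at least $15$ is the incidence structure of a smooth arrangement, the blocks corresponding to the multiple points.

(ii) Inequality (3) is false for topological manifolds, so the proof gives nothing for locally flat spheres.

(iii) The flexes of a cubic show that $14$ cannot be replaced by $2$ in Theorem 1. I do not know whether it can be replaced by $3$.
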